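\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ck}{^\vee}
\newcommand{\ep}{\varepsilon}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\g}{\mathbf g}
\renewcommand{\c}{\mathbf c}
\newcommand{\pidown}{\pi_\downarrow}
\DeclareMathOperator{\Cart}{Cart}
\DeclareMathOperator{\Camb}{Camb}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
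\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Cambrian frameworks for arbitrary exchange matrices]{Cambrian frameworks and root labels for arbitrary exchange matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reading and Speyer used sortable elements to build a Cambrian framework for each acyclic exchange matrix.
We remove the hypothesis of acyclicity.
Every skew-symmetrizable matrix has an explicit Cambrian framework, whose cones are exactly the $\g$-vector cones meeting the interior of the Tits cone.
We also show that the labels remain roots on the entire exchange graph: every $\c$-vector is a root of the Cartan companion.
This is the Root Conjecture of Nakanishi, Stella and Zelevinsky.
Furthermore, a $\c$-vector is a real root if and only if its support contains no oriented cycle.
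\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{intro}
A skew-symmetrizable integer matrix $B$ determines a cluster algebra.
Through its Cartan companion $\Cart(B)$, it also determines a Kac--Moody root system with Weyl group $W$.
Reading and Speyer \cite{RS} introduced \newword{frameworks} in order to reconstruct the former from the latter.
A framework is a graph whose vertices carry bases of the root lattice, called labels, that change along edges by a piecewise-linear rule.
They showed that a framework models part of the exchange graph, with the labels as $\c$-vectors.
For acyclic $B$, they constructed a \newword{Cambrian framework} on the sortable elements of $W$, labeled by real roots.
Speyer and Thomas \cite{ST} then showed, still for acyclic $B$, that the whole exchange graph is a framework labeled by real roots.

By the work of Gross, Hacking, Keel and Kontsevich \cite{GHKK}, the exchange graph is now known to be a framework for every $B$.
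That result does not relate the framework to $W$ or to the root system, and two questions were left for matrices with oriented cycles.

The first is whether there is a Cambrian framework.
Sortable elements for arbitrary orientations were defined in \cite{cycles}, but some of their labels were left undefined there, and finding them was posed as a problem.
The case where $B$ is a single oriented cycle was settled in \cite{oriented}.
Our first theorem treats every $B$.
The terms in it are reviewed in Sections~\ref{background} and~\ref{camb sec}.

\begin{theorem}\label{main camb}
Every skew-symmetrizable integer matrix $B$ has a descending framework $\Camb(B)$ with the following properties.
\begin{enumerate}
\item Its vertices are the sortable elements of $W$, and its full edges are the cover relations of the poset they induce in the weak order.
\item Suppose $v$ is sortable, with support $J$ and sorting word $s_{i_1}\cdots s_{i_k}$, and set $\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$.
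The labels at $v$ are its labels in the Cambrian framework of the acyclic submatrix $B_J$, together with the vectors
\[T_{\beta_k}\cdots T_{\beta_1}(\alpha_r)\quad(r\notin J),\qquad\text{where }T_\beta(\gamma)=\gamma+[\omega(\beta\ck,\gamma)]_+\,\beta.\]
\item Its cones are exactly the $\g$-vector cones that meet the interior of the Tits cone.
A chamber $wD$ lies in the cone of $v$ if and only if $v$ is the largest sortable element weakly below $w$.
\end{enumerate}
\end{theorem}

For acyclic $B$, this is the framework of \cite[Theorem~5.12]{RS}.
Being descending, $\Camb(B)$ is exact, polyhedral, well-connected and simply connected \cite[Theorem~4.20]{RS}.

The second question is whether the labels are roots.
We answer it on the whole exchange graph, not only on its Cambrian part.
Here $E$ is the Euler form of $B$.

\begin{theorem}\label{main root}
Let $B$ be any skew-symmetrizable integer matrix.
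\begin{enumerate}
\item Every $\c$-vector is a root, real or imaginary, of $\Cart(B)$.
\item A $\c$-vector is a real root if and only if its support contains no oriented cycle.
\item Let $\beta$ and $\gamma$ be distinct $\c$-vectors of one seed.
If they have the same sign, then $E(\beta,\gamma)\le0$.
If $\beta$ is positive and $\gamma$ is negative, then $E(\beta,\gamma)\ge0$.
\end{enumerate}
\end{theorem}

Assertion (1) is the Root Conjecture \cite[Conjecture~2.3]{NS}, which Nakanishi and Stella proposed jointly with Zelevinsky.
It was proved for skew-symmetric $B$ by N\'ajera Ch\'avez \cite{NC}, for acyclic $B$ in \cite{ST}, and for $B$ of finite cluster type in \cite{NS}.
In finite cluster type, (2) is also due to Nakanishi and Stella.
Assertion (3) extends the Euler condition (E2) of \cite{RS}, and one inequality of their condition (E1), to every $B$.

The skew-symmetric proof uses nondegenerate potentials.
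Fei \cite{Fei} has recently extended that theory to the skew-symmetrizable matrices that admit a ``good'' realization, but such a realization is an additional hypothesis.
We use no potential.
Instead, we show that every wall of the cluster scattering diagram of $B$ consists of points where the species of $B$, \emph{without relations}, has a semistable module (Theorem~\ref{walls}).
For acyclic quivers, such a description of walls is due to \cite{GHKK} and to Bridgeland \cite{Br}.
Our proof follows a wall backward through the joints that produced it, in the manner of the attractor flow \cite{KS}.
At each joint the relevant algebra is acyclic even though $B$ is not, and Reineke's Harder--Narasimhan identity \cite{Rei03} applies to it.
We also adapt arguments of Schofield \cite{Sch} on general representations.

We conclude with two limitations.
When $W$ is infinite, $\Camb(B)$ models only part of the exchange graph.
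Corollary~\ref{double} supplies a second, antipodal part when $B$ has a reddening sequence, but we have no combinatorial list of the remaining seeds.
Also, our arguments rest on \cite{GHKK}, so they do not give a new proof of sign-coherence.

\section{Frameworks, roots and scattering diagrams}\label{background}
In this section, we fix conventions and state the background results that we use.

\subsection{Frameworks}
Let $B=[b_{ij}]_{i,j\in I}$, and choose positive integers $\delta_i$ with $\delta_ib_{ij}=-\delta_jb_{ji}$.
Draw an arrow $i\to j$ when $b_{ij}<0$.
A subset $J\subseteq I$ is \newword{acyclic} if it contains no oriented cycle.
Let $V$ be a real vector space with a basis of simple roots $\alpha_i$, and set $\alpha_i\ck=\alpha_i/\delta_i$.
The $\alpha_i$ generate the root lattice $L$, and the $\alpha_i\ck$ generate the co-root lattice.
A nonzero vector is \newword{positive} if its coordinates are nonnegative, and its \newword{height} is the sum of its simple root coordinates.
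Write $L^+$ for the set of positive vectors in $L$, and $V_J$ for the span of $\{\alpha_j:j\in J\}$.

The \newword{Euler form} is given by $E(\alpha_i\ck,\alpha_i)=1$ and $E(\alpha_i\ck,\alpha_j)=\min(b_{ij},0)$ for $i\ne j$.
We set
\[\omega(\beta,\gamma)=E(\beta,\gamma)-E(\gamma,\beta),\qquad K(\beta,\gamma)=E(\beta,\gamma)+E(\gamma,\beta).\]
Thus $\omega(\alpha_i\ck,\alpha_j)=b_{ij}$, and $\Cart(B)$ is the matrix $[K(\alpha_i\ck,\alpha_j)]$.

A \newword{framework} is a connected graph, regular of degree $|I|$, in which half-edges are allowed.
At each vertex, each incident edge has a \newword{label} $\beta$, which is a positive or a negative vector, and a \newword{co-label} $\beta\ck$, which is a positive multiple of $\beta$.
A base vertex is labeled by the simple roots and co-labeled by the simple co-roots.
Writing $[a]_+=\max(a,0)$, we require the following.

\medskip\noindent
\textbf{Transition condition:}
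Crossing a full edge labeled $\beta$ replaces $\beta$ by $-\beta$, and replaces each other label $\gamma$ by $\gamma+[\sgn(\beta)\omega(\beta\ck,\gamma)]_+\,\beta$.

\medskip\noindent
The co-labels obey the corresponding rule for $-B^T$.
The \newword{cone} of a vertex is the set of $\theta\in V^*$ that are nonnegative on its labels.
A framework is \newword{descending} if only the base vertex has all labels positive, every negative label lies on a full edge, and one cannot cross negatively labeled edges forever.

By \cite{GHKK,CHL} and \cite[Theorems~3.26 and~4.7]{RS}, the exchange graph with principal coefficients is a framework without half-edges.
Its labels are the $\c$-vectors.
Its cones $\Cone(t)$ are the $\g$-vector cones.
They are distinct for distinct seeds $t$, and they are the maximal cones of a fan.
The labels of each seed form a basis of $L$, so each label is primitive.

\subsection{Roots}
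The group $W$ is generated by the reflections $s_i(\gamma)=\gamma-K(\alpha_i\ck,\gamma)\alpha_i$.
The \newword{real roots} are the $W$-translates of the simple roots.
The positive \newword{imaginary roots} are the $W$-translates of those $d\in L^+$ that have connected support and satisfy $K(\alpha_i,d)\le0$ for all $i$.
These translates are all positive, and a root $\gamma$ is real if and only if $E(\gamma,\gamma)>0$ \cite[Chapter~5]{KacBook}.

Let $D$ be the cone of the base vertex.
The \newword{Tits cone} is the union of the chambers $wD$ for $w\in W$.
No root vanishes at an interior point of $wD$.
The positive roots that are negative there correspond to the finitely many inversions of $w$.

\subsection{The cluster scattering diagram}
Let $\mathfrak g=\prod_{d\in L^+}\CC x^d$, with bracket $[x^d,x^e]=\omega(d,e)x^{d+e}$, and let $G=\exp\mathfrak g$.
We write $\equiv_N$ for congruence modulo terms of height greater than $N$.
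For $z\in\CC$, define
\[\Psi(zx^d)=\exp\sum_{k\ge1}\frac{(-1)^{k-1}}{k^2}z^kx^{kd}.\]
Suppose $\gamma\in L^+$ is primitive.
Let $G_\gamma$ be the abelian group $\exp\prod_k\CC x^{k\gamma}$.
A point $\theta\in\gamma^\perp$ is \newword{general} if $\theta^\perp\cap L=\ZZ\gamma$.

The cluster scattering diagram attaches an element $g_\theta\in G_\gamma$ to each general point $\theta\in\gamma^\perp$.
We use the following three properties, which come from \cite[Sections~1,~2 and~5]{GHKK}.
See \cite{Nak} for an account with the present signs.

\medskip\noindent
\textbf{Consistency:}
Along a generic path, multiply the elements $g_\theta^{\pm1}$ at the crossing points, placing later crossings on the left and using the exponent $+1$ for a crossing from the positive side.
The product depends only on the endpoints of the path.

\medskip
Let $g$ be the product along a path from $D$ to $-D$.
By Consistency, $g_\theta$ is the \newword{middle factor} in the unique factorization $g=g_+g_\theta g_-$ in which the three logarithms involve only those $x^d$ with $\br{\theta,d}$ respectively positive, zero and negative.

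\medskip\noindent
\textbf{Outgoing property:}
Fix $N$ and a general $\theta\in\gamma^\perp$.
For all large $s$, the element at the point $\theta+s\,\omega(\,\cdot\,,\gamma)$, when that point is general, is $\equiv_N\Psi(x^{\alpha_i})^{1/\delta_i}$ if $\gamma=\alpha_i$, and is $\equiv_N1$ if $\gamma$ is not simple.

\medskip\noindent
\textbf{Cluster property:}
The interior of a $\g$-vector cone meets no $\alpha_i^\perp$, and $g_\theta=1$ there.
At a general point of a facet with label $\pm\gamma$, where $\gamma\in L^+$, we have $g_\theta=\Psi(x^\gamma)^c$.
Here $c>0$ is the ratio of the co-label to the label.

\section{Semistable modules}\label{modules}
In this section, we attach a hereditary category to $B$ and estimate the number of its semistable objects.
Throughout, $q$ ranges over the powers of a fixed prime $p$.

\subsection{The species and its quiver}
Let $F_i=\FF_{q^{\delta_i}}$.
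For each arrow $i\to j$, let $M_{ji}$ be the extension of $\FF_q$ of degree $\delta_i|b_{ij}|=\delta_j|b_{ji}|$.
It contains both $F_i$ and $F_j$.
A \newword{module} $X$ consists of finite-dimensional $F_i$-spaces $X_i$ and $F_j$-linear maps $M_{ji}\otimes_{F_i}X_i\to X_j$.
We impose neither relations nor nilpotence.
The \newword{class} of $X$ is $[X]=\sum_i(\dim_{F_i}X_i)\alpha_i$.

Put $Z(X,Y)=\bigoplus_{i\to j}\Hom_{F_j}(M_{ji}\otimes X_i,Y_j)$.
The standard exact sequence
\[0\to\Hom(X,Y)\to\bigoplus_i\Hom_{F_i}(X_i,Y_i)\to Z(X,Y)\to\Ext^1(X,Y)\to0\]
shows that, with dimensions taken over $\FF_q$,
\begin{equation}\label{euler}
\dim\Hom(X,Y)-\dim\Ext^1(X,Y)=E([X],[Y]).
\end{equation}
The module structures on fixed spaces of class $d$ form an $\FF_q$-space $\Rep_d(q)$.
We say that \newword{almost all} modules of class $d$ have a property if it holds for a proportion $1-O(1/q)$ of $\Rep_d(q)$.

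Extending scalars to $\overline\FF_p$ turns modules into representations of a quiver $Q$ that does not depend on $q$.
The vertices of $Q$ are the pairs $(i,\iota)$ with $\iota\in\ZZ/\delta_i$.
It has an arrow $(i,\kappa)\to(j,\kappa)$ for each $i\to j$ and each $\kappa\in\ZZ/\delta_i|b_{ij}|$.
We reserve the word \newword{representation} for representations of $Q$ over $\overline\FF_p$.
A module of class $d=\sum d_i\alpha_i$ becomes a representation with dimension vector $\tilde d$, where $\tilde d_{(i,\iota)}=d_i$.
On such vectors, the Euler form of $Q$ agrees with $E$.

Let $\pi$ be the linear map from dimension vectors of $Q$ to $V$ that sends $(i,\iota)$ to $\alpha_i\ck$.
Then $\pi(\tilde d)=d$, and $\pi$ intertwines the product of the commuting reflections $s_{(i,\iota)}$, for $\iota\in\ZZ/\delta_i$, with $s_i$.
The class of a representation is the image under $\pi$ of its dimension vector.

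For $\theta\in V^*$, write $\theta(X)=\br{\theta,[X]}$.
A module or representation $X$ is \newword{$\theta$-semistable} if $\theta(X)=0$ and $\theta(U)\le0$ for every subobject $U$.
These objects form an abelian category, closed under extensions, whose simple objects are called \newword{$\theta$-stable}.
Let $\Sigma(d)$ be the set of $\theta$ for which some representation of dimension $\tilde d$ is $\theta$-semistable.

Having a subrepresentation of a given dimension vector is a closed condition.
So there is a representation $X_d$ of dimension $\tilde d$ that has only those subdimension vectors which occur in every representation of dimension $\tilde d$.
It is semistable at every point of $\Sigma(d)$.
In particular, $\Sigma(d)$ is a closed polyhedral cone.

\subsection{Counting modules}

\begin{lemma}\label{count}
Let $d\in L^+$ and $\theta\in d^\perp$.
\begin{enumerate}
\item The proportion of $\Rep_d(q)$ having a submodule of class $u$ is $O(q^{E(u,d-u)})$.
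\item If $\theta\in\Sigma(d)$, then almost all modules of class $d$ are $\theta$-semistable. Otherwise none is.
\item If $\theta\in\Sigma(kd)$ for some $k\ge1$, then $\theta\in\Sigma(d)$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $O(q^{\sum\delta_iu_i(d_i-u_i)})$ families of subspaces $U$ of class $u$.
Each is a submodule for a proportion $q^{-\dim Z(U,X/U)}$ of the module structures $X$.
This proves (1).

A module is $\theta$-semistable if and only if its scalar extension is.
Indeed, the smallest subrepresentation maximizing $\theta$ is unique, and so it descends to $\FF_q$.
If $\theta\in\Sigma(d)$, then the unstable representations lie in a hypersurface, whose degree is independent of $q$.
Since $\Rep_d(q)$ is an $\FF_q$-form of the ambient affine space, a proportion $O(1/q)$ of it lies on the hypersurface.
This proves (2).

Suppose $\theta\notin\Sigma(d)$.
In each module $X$ of class $d$, let $U$ be the smallest submodule maximizing $\theta$, so that $\theta(U)>0$.
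Now $\theta$ is positive on nonzero quotients of $U$ and nonpositive on submodules of $X/U$.
Thus $\Hom(U,X/U)=0$.
By (1), for large $q$ some $X$ has $E([U],[X/U])\ge0$, and then $\Ext^1(U,X/U)=0$ by \eqref{euler}.
Hence $\Ext^1(U^k,(X/U)^k)=0$.
As in \cite[Theorem~3.3]{Sch}, this forces every representation of dimension $k\tilde d$ to have a subrepresentation of class $k[U]$.
(The projection from the smooth variety of pairs consisting of a representation and a subrepresentation is proper, and the cokernel of its differential is this $\Ext$ group. The implication is therefore valid in characteristic $p$.)
Thus $\theta\notin\Sigma(kd)$.
\end{proof}

The endomorphism ring of a stable module $X$ is a finite field.
We call its degree over $\FF_q$ the \newword{degree} of $X$.

\begin{lemma}\label{stable}
If $E(d,d)>0$, then a stable module $X$ of class $d$ has degree $E(d,d)$ and satisfies $\Ext^1(X,X)=0$.
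If $E(d,d)\le0$ and almost all modules of class $d$ are $\theta$-stable, then the number of isomorphism classes of these stable modules tends to infinity with $q$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{euler}, because $\Ext^1(X,X)$ is a vector space over $\End X$.
For the second, scalars act trivially, so each isomorphism class occupies at most $q^{\sum\delta_id_i^2}/(q-1)$ points of $\Rep_d(q)$.
The number of classes is therefore at least $(1-O(1/q))(q-1)q^{-E(d,d)}$.
\end{proof}

\subsection{Consequences of Kac's theorem}
Kac's theorem \cite{Kac} applies to any quiver without loops.
It says that the dimension vectors of indecomposable representations are the positive roots of the quiver, and that each positive real root has a unique indecomposable.

\begin{lemma}\label{root}
If $\gamma\in L^+$ is primitive and $\Sigma(\gamma)$ contains a general point $\theta$, then $\gamma$ is a root of $\Cart(B)$.
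\end{lemma}
\begin{proof}
Some representation is $\theta$-stable.
Its dimension vector $u$ is a root of $Q$, and $\pi(u)$ is a positive multiple of $\gamma$ because $\theta$ is general.
Thus every $w\gamma$ is proportional to the image under $\pi$ of a root of $Q$.
In particular, $w\gamma$ is positive or negative and has connected support.
Let $\beta$ be a positive vector of least height in $\pm W\gamma$.
If $K(\alpha_i,\beta)\le0$ for all $i$, then $\beta$ is an imaginary root.
Otherwise some $s_i\beta$ has smaller height, and so is negative.
Then $\beta$ is a primitive multiple of $\alpha_i$, so $\beta=\alpha_i$.
\end{proof}

\begin{lemma}\label{cycle}
Let $d\in L^+$ and $w\in W$.
Suppose there is a nonempty open set of representations of dimension $\tilde d$ that have no indecomposable summand $Y$ with $w^{-1}[Y]$ positive.
Then the support of $d$ is acyclic.
\end{lemma}
\begin{proof}
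An imaginary positive root of $Q$ stays positive under the Weyl group of $Q$.
So all the summands in question have real roots as dimension vectors.
The open set therefore meets only finitely many orbits, and one orbit is dense.
An oriented cycle in the support of $d$ would give an oriented cycle of $Q$ in the support of $\tilde d$.
The trace around that cycle would be a nonconstant invariant function, which is impossible when there is a dense orbit.
\end{proof}

\section{Walls}\label{wall sec}
In this section, we show that the walls of the scattering diagram lie in the cones $\Sigma(\gamma)$.
For the induction to succeed, we must also control the elements on real walls.

\subsection{Permitted elements}
Let $\gamma\in L^+$ be primitive and let $\theta\in\gamma^\perp$ be general.
We define which elements of $G_\gamma$ are \newword{permitted at $\theta$}.
\begin{itemize}
\item If $\theta\notin\Sigma(\gamma)$, only the identity is permitted.
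\item If $\theta\in\Sigma(\gamma)$ and $E(\gamma,\gamma)>0$, the permitted elements are $\Psi(zx^\gamma)^{1/E(\gamma,\gamma)}$ for $z\in\CC$.
\item If $\theta\in\Sigma(\gamma)$ and $E(\gamma,\gamma)\le0$, every element is permitted.
\end{itemize}

\begin{theorem}\label{walls}
For every $N$ and every general $\theta\in\gamma^\perp$, the element $g_\theta$ is $\equiv_N$ to an element permitted at $\theta$.
In particular, if $g_\theta\neq1$, then $\theta\in\Sigma(\gamma)$ and $\gamma$ is a root.
\end{theorem}

We reduce the theorem to a statement in codimension two.
Fix $N$, and let $U_N$ be the finite set of positive vectors of height at most $N$ in the co-root lattice.
For $\gamma$ of height at most $N$, the signs of $\theta$ on $U_N$ determine $g_\theta$ up to $\equiv_N$, and they determine whether $\theta\in\Sigma(\gamma)$.

A \newword{joint} is a point $\theta_0$ such that $\theta_0^\perp\cap L$ spans a plane $P$ on which $\omega$ is nonzero.
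Order the primitive vectors of $L^+\cap P$ of height at most $N$ by setting $\beta\prec\beta'$ when $\omega(\beta,\beta')>0$.
For each such $\beta$, put
\[\theta_\beta^\pm=\theta_0\pm\ep\,\omega(\,\cdot\,,\beta).\]
Here $\ep>0$ is chosen so that these points are general in $\beta^\perp$, and so small that no nonzero sign of $\theta_0$ on $U_N$ changes.
Consistency around $\theta_0$ says that
\begin{equation}\label{consistent}
\prod_{\beta\text{ increasing}}g_{\theta_\beta^+}\ \equiv_N\prod_{\beta\text{ decreasing}}g_{\theta_\beta^-}.
\end{equation}

\begin{prop}\label{joint}
Let $\theta_0$ be a joint, and for each $\beta$ let $h_\beta$ be permitted at $\theta_\beta^+$.
Define $h'_\beta\in G_\beta$, uniquely up to $\equiv_N$, by
\[\prod_{\beta\text{ increasing}}h_\beta\ \equiv_N\prod_{\beta\text{ decreasing}}h'_\beta.\]
Then each $h'_\gamma$ is $\equiv_N$ to an element permitted at $\theta_\gamma^-$.
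\end{prop}

\begin{proof}[Proof of Theorem~\ref{walls}, given Proposition~\ref{joint}]
We argue by induction on $N$, the case $N=0$ being trivial.
We may assume that $\gamma$ has height at most $N$.
Consider the ray $\theta+s\,\omega(\,\cdot\,,\gamma)$ for $s\ge0$.
The signs on $U_N$ change at finitely many of its points, and we claim that each such point $\theta_0$ is a joint.
Since $\theta$ is general, the functional $\omega(\,\cdot\,,\gamma)$ vanishes on $\theta_0^\perp\cap L$ only at multiples of $\gamma$.
So this lattice has rank at most $2$.
It contains a vector not parallel to $\gamma$, and the claim follows.

For large $s$, the assertion holds by the Outgoing property, since $\Sigma(\alpha_i)=\alpha_i^\perp$ and $E(\alpha_i,\alpha_i)=\delta_i$.
We now decrease $s$ and pass the joints one at a time.
At a joint, we already know that $g_{\theta_\gamma^+}\equiv_Nh_\gamma$ with $h_\gamma$ permitted.
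For each $\beta\ne\gamma$, induction gives a permitted $h_\beta$ with $g_{\theta_\beta^+}\equiv_{N-1}h_\beta$.
The discrepancy between these two elements lies in $G_\beta$ and is central modulo height greater than $N$.
It therefore affects only the factor indexed by $\beta$ on the right side of \eqref{consistent}.
Thus $g_{\theta_\gamma^-}\equiv_Nh'_\gamma$, and Proposition~\ref{joint} carries the assertion past the joint.
The final sentence of the theorem follows by Lemma~\ref{root}.
\end{proof}

\subsection{The category at a joint}
We now prove Proposition~\ref{joint}.
The plan is to realize the elements $h_\beta$ by $\theta_0$-stable modules, and then to keep only enough extensions between these modules to account for $\omega$.

\begin{lemma}\label{incoming}
If $\theta_\beta^+\in\Sigma(\beta)$, then almost all modules of class $\beta$ are $\theta_0$-stable.
\end{lemma}
\begin{proof}
Almost all modules $X$ of class $\beta$ are $\theta_\beta^+$-semistable, and hence $\theta_0$-semistable.
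They are $\theta_\beta^+$-stable, because $\beta$ is primitive and $\theta_\beta^+$ is general.
Suppose such an $X$ has a proper nonzero submodule $U$, of class $u$, with $\theta_0(U)=0$.
Then $\ep\,\omega(u,\beta)=\theta_\beta^+(U)<0$.
Also $\Hom(X/U,U)=0$, since $\End X$ is a field.
Therefore
\[E(u,\beta-u)=\omega(u,\beta)+E(\beta-u,u)<0.\]
By Lemma~\ref{count}(1), this occurs for a proportion $O(1/q)$ of the modules.
\end{proof}

Let $q$ be large.
For each $\beta$ with $h_\beta\ne1$, we choose $\theta_0$-stable modules of class $\beta$, using Lemmas~\ref{stable} and~\ref{incoming}.
If $E(\beta,\beta)>0$, we choose one, and its degree is $E(\beta,\beta)$.
If $E(\beta,\beta)\le0$, we choose $N$ non-isomorphic ones of the same degree.
This is possible because degrees are bounded independently of $q$.

Call the chosen modules $X_a$ for $a\in A$.
Write $\beta_a$ for their classes, $e_a$ for their degrees, and $K_a=\End X_a$.
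We restrict $q$ to an infinite set on which the numbers $e_a$ are constant.
The first $N$ power sums of $N$ complex numbers can be prescribed arbitrarily.
So there are $z_a\in\CC$ with
\begin{equation}\label{split}
h_\beta\equiv_N\prod_{a:\,\beta_a=\beta}\Psi(z_ax^\beta)^{1/e_a}\qquad\text{for every }\beta.
\end{equation}

Write $a\prec b$ when $\beta_a\prec\beta_b$.
Non-isomorphic stable modules have no nonzero maps between them.
So for $a\prec b$, equation \eqref{euler} gives
\[\dim\Ext^1(X_b,X_a)=\omega(\beta_a,\beta_b)+\dim\Ext^1(X_a,X_b).\]
Both $\Ext$ groups are modules over $K_a\otimes_{\FF_q}K_b$, which is a product of fields of degree $\operatorname{lcm}(e_a,e_b)$.
Hence there is a sub-bimodule $N_{ab}\subseteq Z(X_b,X_a)$, of dimension $\omega(\beta_a,\beta_b)$, that injects into $\Ext^1(X_b,X_a)$.

Let $\mathcal C$ be the category whose objects $Y$ consist of finite-dimensional $K_a$-spaces $Y_a$ and $K_b$-linear maps $\phi_{ab}:Y_b\to Y_a\otimes_{K_a}N_{ab}$ for $a\prec b$.
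This is the module category of an acyclic species.
Its simple objects $S_a$ satisfy $\Ext^1(S_b,S_a)=N_{ab}$ for $a\prec b$, and have no other extensions.
For a dimension vector $m\in\ZZ_{\ge0}^A$, put $[m]=\sum m_a\beta_a$.
The Euler form $E_A$ of $\mathcal C$, computed over $\FF_q$, then satisfies
\begin{equation}\label{pullback}
E_A(m,m')-E_A(m',m)=\omega([m],[m']).
\end{equation}
We write $[Y]=[m]$ when $Y$ has dimension vector $m$.

Define a module $\Phi Y$ by starting with $\bigoplus_aY_a\otimes_{K_a}X_a$ and adding off-diagonal terms to its structure maps, as follows.
If $y\in Y_b$ and $\phi_{ab}(y)=\sum y'\otimes\zeta$, then the added term sends $\mu\otimes(y\otimes\xi)$ to $\sum y'\otimes\zeta(\mu\otimes\xi)$, for $\mu$ in an arrow bimodule and $\xi\in X_b$.
The functor $\Phi$ is exact, and $\Phi S_a=X_a$.

\begin{lemma}\label{embed}
The functor $\Phi$ is fully faithful and is injective on $\Ext^1$.
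Each $\Phi Y$ is $\theta_0$-semistable, and each submodule $U\subseteq\Phi Y$ with $\theta_0(U)=0$ is the image of a subobject of $Y$.
\end{lemma}
\begin{proof}
Between simple objects, $\Phi$ is bijective on $\Hom$ and injective on $\Ext^1$ by construction.
The five lemma and induction on length extend both statements to all objects.
The module $\Phi Y$ is an iterated extension of the $X_a$, so it is $\theta_0$-semistable with the $X_a$ as its stable factors.
If $U\ne0$, then $U$ contains some $X_a$.
By fullness, the inclusion $X_a\to\Phi Y$ comes from an inclusion $S_a\to Y$.
We pass to $Y/S_a$ and finish by induction.
\end{proof}

Say that $Y$ is \newword{semistable of slope $\gamma$} if $[Y]$ is a multiple of $\gamma$ and $\omega([Y'],\gamma)\ge0$ for every subobject $Y'$.
Lemma~\ref{embed} and the choice of $\ep$ show the following.
\begin{equation}\label{transfer}
\parbox{0.8\textwidth}{If $Y$ is semistable of slope $\gamma$ and $[Y]$ has height at most $N$, then $\Phi Y$ is $\theta_\gamma^-$-semistable.}
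\end{equation}

\begin{proof}[Proof of Proposition~\ref{joint}]
Consider the algebra over $\mathbb Q(\nu)$ with basis $y^m$, for $m\in\ZZ_{\ge0}^A$, and product $y^my^{m'}=\nu^{\omega([m],[m'])}y^{m+m'}$.
We set $y^m=0$ when $[m]$ has height greater than $N$.
Let $R\subset\mathbb Q(\nu)$ be the ring of functions with no pole on the positive real axis.
The elements $y^m/(\nu-\nu^{-1})$, for $m\ne0$, span a nilpotent Lie algebra over $R$.
Setting $\nu=1$ and sending $y^m/(\nu-\nu^{-1})$ to $z^mx^{[m]}$ defines a Lie homomorphism to the truncation of $\mathfrak g$.
We call this map the \newword{classical limit}.
The corresponding group contains the quantum dilogarithm
\[\EE_e(y^m)=\exp\sum_{k\ge1}\frac{(-1)^{k-1}y^{km}}{k(\nu^{ek}-\nu^{-ek})},\]
whose classical limit is $\Psi(z^mx^{[m]})^{1/e}$.
At $\nu=\sqrt q$, Euler's identity expresses it as $\sum_{r\ge0}\nu^{er^2}y^{rm}/|GL_r(\FF_{q^e})|$.

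In this group there is a unique factorization
\begin{equation}\label{quantum}
\prod_{a\text{ increasing}}\EE_{e_a}(y^a)=\prod_{\gamma\text{ decreasing}}Z_\gamma,
\end{equation}
where $Z_\gamma$ involves only those $y^m$ with $[m]\in\ZZ\gamma$.
By \eqref{split}, the classical limit of $Z_\gamma$ is $h'_\gamma$.

Now set $\nu=\sqrt q$, and give an object $Y\in\mathcal C$ of dimension vector $m$ the weight $\nu^{E_A(m,m)}y^m/|\Aut Y|$.
By Riedtmann's formula and \eqref{pullback}, the sum of the weights of all pairs $Y'\subseteq Y$ with prescribed subobject and quotient is the product of the weights of the subobject and the quotient.
Each object has a unique filtration whose factors are sums of copies of the $S_a$ in increasing order.
It also has a unique Harder--Narasimhan filtration, with slopes in decreasing order.
Thus, as in \cite{Rei03}, the left side of \eqref{quantum} is the total weight of $\mathcal C$, and $Z_\gamma$ is the total weight of the objects that are semistable of slope $\gamma$.
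We consider three cases.

\smallskip\noindent
\textbf{Case 1:} $\theta_\gamma^-\notin\Sigma(\gamma)$.
By Lemma~\ref{count}(2,3), no nonzero module is $\theta_\gamma^-$-semistable.
By \eqref{transfer}, $Z_\gamma=1$ at infinitely many values of $\nu$.
So $Z_\gamma=1$ identically, and $h'_\gamma\equiv_N1$.

\smallskip\noindent
\textbf{Case 2:} $\theta_\gamma^-\in\Sigma(\gamma)$ and $e=E(\gamma,\gamma)>0$.
For large $q$ there is a $\theta_\gamma^-$-stable module $X$ of class $\gamma$.
Any $\theta_\gamma^-$-stable module $X'$ has $E([X],[X'])>0$, so $\Hom(X,X')\neq0$ and $X'\cong X$.
By Lemma~\ref{stable}, $X$ has degree $e$ and no self-extensions.
So every $\theta_\gamma^-$-semistable module is a direct power of $X$.
By \eqref{transfer} and Lemma~\ref{embed}, either $Z_\gamma=1$, or the objects counted by $Z_\gamma$ are the powers of a single $Y$ with $\Phi Y\cong X$.
In the latter case $\End Y=\FF_{q^e}$ and $\Ext^1(Y,Y)=0$, so $Z_\gamma=\EE_e(y^m)$, where $m$ is the dimension vector of $Y$ and $[m]=\gamma$.
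One of these finitely many formulas holds for infinitely many $q$, and hence identically in $\nu$.
Its classical limit is permitted.

\smallskip\noindent
\textbf{Case 3:} $\theta_\gamma^-\in\Sigma(\gamma)$ and $E(\gamma,\gamma)\le0$.
Every element of $G_\gamma$ is permitted.
\end{proof}

\section{Root labels}\label{root sec}
In this section, we prove Theorem~\ref{main root}.
For a label $\gamma$, write $|\gamma|$ for the positive one of $\pm\gamma$.

\subsection{The Root condition and the Euler conditions}
The general points of a facet are dense in it, and $\Sigma(|\gamma|)$ is closed.
So Theorem~\ref{walls} and the Cluster property give the following corollary, which includes Theorem~\ref{main root}(1).

\begin{cor}\label{facet}
Every $\c$-vector $\gamma$ is a root, and every facet of a $\g$-vector cone with label $\gamma$ lies in $\Sigma(|\gamma|)$.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{main root}(3)]
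It is enough to show in each case that every map $X_{|\beta|}\to X_{|\gamma|}$ is zero, because then $E(|\beta|,|\gamma|)\le0$.
Let $u$ be the class of the image of such a map.
By Corollary~\ref{facet}, $u$ is nonnegative on the facet labeled $\beta$ and nonpositive on the facet labeled $\gamma$.
Expanding $u$ in the basis of labels, we obtain
\begin{equation}\label{image}
u=-a\beta+b\gamma\qquad\text{with }a,b\ge0.
\end{equation}
If $\beta$ is positive and $\gamma$ is negative, this forces $u=0$.

Suppose $\beta$ and $\gamma$ have the same sign.
Name them $\kappa$ and $\lambda$ so that $\sgn(\kappa)\omega(\kappa,\lambda)\le0$.
By the Transition condition, crossing $\kappa$ preserves $\lambda$, and then crossing $\lambda$ preserves $-\kappa$.
So some seed has both $-\beta$ and $-\gamma$ as labels.
At that seed, \eqref{image} reads $u=a'\beta-b'\gamma$ with $a',b'\ge0$.
Comparing the two expressions gives $u=0$.
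\end{proof}

\subsection{Real labels}
Let $\gamma\in L^+$ be such that $\pm\gamma$ is a label, and let $\theta$ be a general point of a corresponding facet.
If $\gamma$ is real, apply Lemma~\ref{cycle} to the $\theta$-semistable representations of dimension $\tilde\gamma$, taking $w$ to be the reflection in $\gamma$.
The class of each summand is a positive multiple of $\gamma$, so the lemma shows that $\gamma$ has acyclic support.
The following proposition completes the proof of Theorem~\ref{main root}.

\begin{prop}\label{real}
If the support $J$ of $\gamma$ is acyclic, then $\gamma$ is real.
\end{prop}

We will show that an imaginary root with acyclic support cannot carry the element $\Psi(x^\gamma)^c$.
The argument folds a second quiver, dual to $Q$.
Foldings of scattering diagrams are studied in \cite{CMQ,Zhou}.
We first recall a formula of Reineke.

Let $Q'$ be an acyclic quiver, with Euler form $E'$ and antisymmetrization $\omega'$, and form the Lie algebra $\mathfrak g'$ as before.
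Let $g'$ be the product of the $\Psi(x^a)$ over the vertices $a$, with the head of each arrow to the left of its tail.
Let $g'_0$ be the middle factor of $g'$ for a linear functional $\theta'$.
Adjoin a variable $f_a$, and let $x^u$ act as the derivation
\[x^{u'}\mapsto\omega'(u,u')x^{u+u'},\qquad f_a\mapsto u_ax^uf_a.\]
Then, by \cite[Theorem~2.1]{Rei10} (see also \cite[Section~10]{Br}),
\begin{equation}\label{framed}
g'_0(f_a)=f_a\sum_u\chi(\mathcal M_{u,a})\,x^u.
\end{equation}
Here $\mathcal M_{u,a}$ is the moduli space of pairs $(Y,\eta)$, where $Y$ is a $\theta'$-semistable complex representation of dimension $u$, and $\eta\in Y_a$ lies in no proper $\theta'$-semistable subrepresentation.
This space is smooth and projective, with no odd cohomology \cite{ER}.
So its Euler characteristic $\chi(\mathcal M_{u,a})$ is positive whenever it is nonempty.

\begin{proof}[Proof of Proposition~\ref{real}]
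Number $J$ as $1,\ldots,m$ so that $b_{ij}>0$ implies $i<j$.
Mutating the initial seed at $m,m-1,\ldots,1$ crosses facets labeled $\alpha_m,\ldots,\alpha_1$.
From the resulting cone, we can reach $-D$ while keeping all $\alpha_j$ with $j\in J$ negative.
Thus the homomorphism that kills every $x^d$ with $d\notin V_J$ sends $g$ to
\[g_J=\Psi(x^{\alpha_1})^{1/\delta_1}\cdots\Psi(x^{\alpha_m})^{1/\delta_m}.\]
It follows that $g_\theta=\Psi(x^\gamma)^c$ is the middle factor of $g_J$.

Let $\ell$ be a common multiple of the $\delta_i$, and put $n_i=\ell/\delta_i$.
Let $Q'$ have vertices $(i,\iota)$ for $i\in J$ and $\iota\in\ZZ/n_i$.
Give it an arrow $(i,\kappa)\to(j,\kappa)$ for each $i\to j$ and each $\kappa\in\ZZ/n_j|b_{ij}|$.
This makes sense because $n_j|b_{ij}|=n_i|b_{ji}|$.
Adding $1$ to $\iota$ and $\kappa$ defines an automorphism $\sigma$ of $Q'$.
Let $\pi'$ send $(i,\iota)$ to $\alpha_i$.
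A check on basis vectors gives
\begin{equation}\label{average}
\sum_{k=0}^{\ell-1}E'(u,\sigma^ku')=E(\pi'u,\pi'u').
\end{equation}
Consequently $x^u\mapsto x^{\pi'u}/\ell$ is a Lie homomorphism on the $\sigma$-invariant part of $\mathfrak g'$.
It sends $g'$ to $g_J$.
Take $\theta'=\theta\circ\pi'$.
By uniqueness of factorizations, $g'_0$ is $\sigma$-invariant and is sent to $\Psi(x^\gamma)^c$.

Write $\log g'_0=\sum\lambda_ux^u$, where each $\pi'u$ is a multiple of $\gamma$, and specialize $x^u\mapsto x^{\pi'u}$ in \eqref{framed}.
By \eqref{average} and $\sigma$-invariance, the derivation $\log g'_0$ sends each $x^{u'}$ with $\pi'u'\in\ZZ\gamma$ to a series that specializes to zero.
For $a=(i,\iota)$, we therefore obtain
\[\sum_u\chi(\mathcal M_{u,a})x^{\pi'u}=\exp\sum_u\lambda_uu_ax^{\pi'u}=(1+x^\gamma)^{c\delta_i\gamma_i},\]
where the second equality uses $\sigma$-invariance to replace $u_a$ by $(\pi'u)_i/n_i$.
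The left side has nonnegative coefficients, so the positive exponent $c\delta_i\gamma_i$ is an integer.
Thus $\mathcal M_{u,a}$ is nonempty for some $u\ne0$, but for only finitely many $u$.
In particular, $Q'$ has a $\theta'$-stable representation $Y$.

Suppose $E(\gamma,\gamma)\le0$.
Since $\Hom(Y,Y)\ne0$, equation \eqref{average} gives a $k$ with $\Ext^1(Y,\sigma^kY)\neq0$.
Put $Y_r=\sigma^{rk}Y$ and $U_0=Y$.
Given $U_r$ containing $Y_r$, the map $\Ext^1(U_r,Y_{r+1})\to\Ext^1(Y_r,Y_{r+1})$ is onto, because the category is hereditary.
So there is a nonsplit extension $U_{r+1}$ of $U_r$ by $Y_{r+1}$.
Any map from $U_{r+1}$ to a stable representation vanishes on $Y_{r+1}$, as otherwise it would split the extension.
Hence each $U_r$ has a unique maximal proper semistable subrepresentation, with quotient $Y$.
For $a$ in the support of $Y$, every $U_r$ thus gives a point of some $\mathcal M_{u,a}$.
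This contradicts the finiteness found above, so $E(\gamma,\gamma)>0$.
\end{proof}

\section{Cambrian frameworks}\label{camb sec}
In this section, we prove Theorem~\ref{main camb}.
Corollary~\ref{facet} is what allows us to locate the labels that are not seen by any acyclic submatrix.

\subsection{Sortable elements}
For acyclic $J$, let $c_J$ be the product of the $s_j$ for $j\in J$, with $s_i$ before $s_j$ whenever $b_{ij}>0$.
These $s_j$ generate a subgroup $W_J$.
The \newword{sorting word} of $v\in W_J$ is the leftmost subword of $c_Jc_Jc_J\cdots$ that is a reduced word for $v$.
The element $v$ is \newword{$c_J$-sortable} if the sets of letters taken from successive copies of $c_J$ are weakly decreasing.
Neither notion changes when $J$ is enlarged to another acyclic set, apart from commutations of letters.

Following \cite{cycles}, we call $v\in W$ \newword{sortable} if it is $c_J$-sortable for some acyclic $J$.
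Among the sortable elements weakly below $w$ in the weak order there is a largest one, $\pidown(w)$ \cite[Proposition~1.1]{cycles}.

For $w\in W$, let $w_J\in W_J$ be the element whose inversions are the inversions of $w$ that lie in $W_J$.
Then $w_J\le w$.
A point in the interior of $wD$ restricts, on $V_J$, to a point in the interior of the chamber of $w_J$.
We use the following results on the acyclic case \cite[Theorem~5.10, Lemma~5.11 and Theorem~5.12]{RS}.
\begin{enumerate}
\item[(C1)] The Hasse diagram of the $c_J$-sortable elements, with half-edges added, is a descending framework for $B_J$.
Crossing the negative labels at $v$ leads to the elements covered by $v$.
\item[(C2)] If $v$ and $vs_i$ are $c_J$-sortable and $v<vs_i$, then the edge between them has label $v\alpha_i$ at $v$.
\item[(C3)] The chamber of $w\in W_J$ lies in the cone of $v$ if and only if $v=\pidown(w)$.
\end{enumerate}

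\subsection{The construction}
A \newword{$J$-seed} is a seed obtained from the initial seed by mutations with indices in $J$.

\begin{lemma}\label{restrict}
The labels of a $J$-seed are the labels of the corresponding seed for $B_J$, together with one positive vector in $\alpha_r+V_J$ for each $r\notin J$.
A $J$-seed is determined by its labels in $V_J$.
\end{lemma}
\begin{proof}
The first statement follows from the Transition condition by induction.
Suppose two $J$-seeds have the same labels in $V_J$.
Choose $\theta$ positive on these labels, and then make $\br{\theta,\alpha_r}$ large for all $r\notin J$.
The resulting point is interior to both cones, so the seeds coincide.
\end{proof}

Suppose $v$ is $c_J$-sortable.
By (C1) and Lemma~\ref{restrict}, there is a unique $J$-seed $t(v)$ whose labels in $V_J$ are the Cambrian labels of $v$ for $B_J$.
Each prefix of the sorting word of $v$ represents a $c_J$-sortable element.
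So by (C2), we reach $t(v)$ from the initial seed by crossing the positive labels $\beta_1,\ldots,\beta_k$ of Theorem~\ref{main camb}(2), in that order.
It follows that $t(v)$ does not depend on the choice of $J$.
It also follows, by the Transition condition, that its labels are those listed in Theorem~\ref{main camb}(2).

\begin{prop}\label{tits}
Let $w\in W$ and let $v$ be sortable.
Then $wD\subseteq\Cone(t(v))$ if and only if $v=\pidown(w)$.
\end{prop}
\begin{proof}
We first show that $wD$ lies in some $\Cone(t(v))$.
Choose generic points $\theta$ and $\rho$ in the interiors of $wD$ and $D$.
Follow the path $\theta+s\rho$ as $s$ decreases from a large value to $0$.
The path starts in $D$.
It meets only finitely many hyperplanes orthogonal to roots, namely those of the inversions of $w$, and it meets them one at a time.
By Corollary~\ref{facet}, the path can leave a $\g$-vector cone only at one of these moments.
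It then passes through the relative interior of a facet into the adjacent cone.
So $\theta$ lies in $\Cone(t)$, for a seed $t$ reached by crossing positive labels $\gamma_1,\ldots,\gamma_m$ at times $s_1,\ldots,s_m>0$.
Since every label is a root, $\Cone(t)$ contains all of $wD$.

By Corollary~\ref{facet}, $X_{\gamma_j}$ is $(\theta+s_j\rho)$-semistable.
Hence $\theta(U)\le0$ for every subrepresentation $U$ of $\bigoplus_jX_{\gamma_j}$.
This condition on subrepresentations is open, and a summand $Y$ with $\theta(Y)\le0$ cannot have $w^{-1}[Y]$ positive.
By Lemma~\ref{cycle}, the support $J$ of $\sum_j\gamma_j$ is acyclic.
Lemma~\ref{restrict} now shows, by induction, that each of the $m$ mutations has its index in $J$.
Thus $t$ is a $J$-seed, and the corresponding cone for $B_J$ contains the chamber of $w_J$.
By (C3) and the fan property, that cone is the Cambrian cone of $\pidown(w_J)$.
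So $t=t(\pidown(w_J))$.

It remains to show that $wD\subseteq\Cone(t(v))$ implies $v=\pidown(w)$.
Applying (C3) to the support $J$ of $v$ gives $v=\pidown(w_J)\le w$, and so $v\le\pidown(w)$.
The support $J'$ of $\pidown(w)$ is acyclic and therefore is an acyclic set containing $J$.
Applying (C3) to $J'$ gives $v=\pidown(w_{J'})$.
Since $\pidown(w)\le w_{J'}$, we conclude that $v\ge\pidown(w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main camb}]
By Proposition~\ref{tits}, the map $v\mapsto t(v)$ is injective.
Let $\Camb(B)$ be the subgraph of the exchange graph induced by its image, with each edge that leaves the image retained as a half-edge.

Let $v$ have support $J$.
By Lemma~\ref{restrict}, the negative labels of $t(v)$ lie in $V_J$.
Everything below $v$ in the weak order lies in $W_J$.
So by (C1), crossing these labels leads precisely to the seeds $t(v')$ for which $v$ covers $v'$ among sortable elements.
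Every full edge has a negative label at one of its ends, so this proves (1).
It also shows that $\Camb(B)$ is connected and descending.
The other conditions on a framework are inherited from the exchange graph.

Assertion (2) was proved above.
A full-dimensional cone that meets the interior of the Tits cone meets the interior of some chamber $wD$.
So (3) follows from Proposition~\ref{tits} and the fan property.
\end{proof}

\begin{example}
Consider the matrix $B=\begin{psmallmatrix*}[r]0&1&-1\\-1&0&1\\2&-2&0\end{psmallmatrix*}$, which is discussed in \cite{cycles}.
The element $v=s_2s_3s_2$ is sortable, with
\[(\beta_1,\beta_2,\beta_3)=(\alpha_2,\ \alpha_2+\alpha_3,\ \alpha_2+2\alpha_3).\]
The corresponding co-roots are $\alpha_2\ck$, $2\alpha_2\ck+\alpha_3\ck$ and $\alpha_2\ck+\alpha_3\ck$.
Their $\omega$-pairings with $\alpha_1$ are $-1$, $0$ and $1$.
So the label of $v$ for $r=1$ is $\alpha_1+\alpha_2+2\alpha_3$.
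Its support is an oriented cycle.
Its $K$-pairings with the simple co-roots are $-1$, $-1$ and $0$, so it is an imaginary root, as Theorem~\ref{main root} predicts.
\end{example}

We close by extending the doubled Cambrian fan of \cite{affine,oriented}.
The matrix $B$ has a \newword{reddening sequence} if $-D$ is a $\g$-vector cone.

\begin{cor}\label{double}
The matrix $B$ has a reddening sequence if and only if some $\g$-vector cone meets the interior of the negative of the Tits cone.
In that case, the $\g$-vector cones meeting this interior are exactly the negatives of the cones of $\Camb(-B)$.
\end{cor}
\begin{proof}
Suppose a $\g$-vector cone contains a generic point $\theta$ of $-wD$.
For generic $\rho$ in the interior of $D$, the path $\theta-s\rho$, for $s\ge0$, meets finitely many hyperplanes orthogonal to roots, one at a time.
As in the proof of Proposition~\ref{tits}, it leads to a $\g$-vector cone containing $-D$.
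By the Cluster property, that cone equals $-D$.
The converse is immediate.

If $-D$ is a $\g$-vector cone, negate all labels and co-labels of the exchange graph.
The result satisfies the conditions for a framework for $-B$, has no half-edges, and is based at the seed whose cone was $-D$.
So the $\g$-vector fan of $-B$ is the negative of that of $B$, and we apply Theorem~\ref{main camb}(3) to $-B$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Br} T. Bridgeland, \emph{Scattering diagrams, Hall algebras and stability conditions}, Algebr. Geom. \textbf{4} (2017).
\bibitem{CHL} P. Cao, M. Huang and F. Li, \emph{A conjecture on $C$-matrices of cluster algebras}, Nagoya Math. J. \textbf{238} (2020).
\bibitem{CMQ} Q. Chen, T. Mandel and F. Qin, \emph{Stability scattering diagrams and quiver coverings}, arXiv:2306.04104.
\bibitem{ER} J. Engel and M. Reineke, \emph{Smooth models of quiver moduli}, Math. Z. \textbf{262} (2009).
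\bibitem{Fei} J. Fei, \emph{Ramified quivers with potentials, monodromy characters, and cluster bases I}, arXiv:2610.09868.
\bibitem{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).
\bibitem{Kac} V. Kac, \emph{Infinite root systems, representations of graphs and invariant theory}, I, Invent. Math. \textbf{56} (1980); II, J. Algebra \textbf{78} (1982).
\bibitem{KacBook} V. Kac, \emph{Infinite-dimensional Lie algebras}, third edition, Cambridge University Press, 1990.
\bibitem{KS} M. Kontsevich and Y. Soibelman, \emph{Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry}, in Homological mirror symmetry and tropical geometry, Springer, 2014.
\bibitem{NC} A. N\'ajera Ch\'avez, \emph{On the $\c$-vectors of an acyclic cluster algebra}, Int. Math. Res. Not. (2015), arXiv:1203.1415.
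\bibitem{Nak} T. Nakanishi, \emph{Cluster algebras and scattering diagrams}, MSJ Memoirs \textbf{41}, 2023.
\bibitem{NS} T. Nakanishi and S. Stella, \emph{Diagrammatic description of $c$-vectors and $d$-vectors of cluster algebras of finite type}, Electron. J. Combin. \textbf{21} (2014), arXiv:1210.6299.
\bibitem{cycles} N. Reading and D. E. Speyer, \emph{Sortable elements for quivers with cycles}, Electron. J. Combin. \textbf{17} (2010), arXiv:0907.2849.
\bibitem{RS} N. Reading and D. E. Speyer, \emph{Combinatorial frameworks for cluster algebras}, Int. Math. Res. Not. (2016), arXiv:1111.2652.
\bibitem{oriented} N. Reading and D. E. Speyer, \emph{A Cambrian framework for the oriented cycle}, Electron. J. Combin. \textbf{22} (2015), arXiv:1506.04210.
\bibitem{affine} N. Reading and D. E. Speyer, \emph{Cambrian frameworks for cluster algebras of affine type}, Trans. Amer. Math. Soc. \textbf{370} (2018), arXiv:1504.00260.
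\bibitem{Rei03} M. Reineke, \emph{The Harder--Narasimhan system in quantum groups and cohomology of quiver moduli}, Invent. Math. \textbf{152} (2003).
\bibitem{Rei10} M. Reineke, \emph{Poisson automorphisms and quiver moduli}, J. Inst. Math. Jussieu \textbf{9} (2010).
\bibitem{Sch} A. Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. \textbf{65} (1992).
\bibitem{ST} D. E. Speyer and H. Thomas, \emph{Acyclic cluster algebras revisited}, in Algebras, quivers and representations, Abel Symp. \textbf{8}, Springer, 2013.
\bibitem{Zhou} Y. Zhou, \emph{Cluster structures and subfans in scattering diagrams}, SIGMA \textbf{16} (2020), 013.
\end{thebibliography}

\end{document}
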